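\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ddb}{\partial\bar\partial}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title{Zeros of confluent $A$-hypergeometric functions
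and wild harmonic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Sturm type theorem for all linear ordinary differential
equations with rational coefficients, allowing irregular
singularities. The oscillation of the solutions is bounded above and
below by the spectral curve of the associated Higgs bundle. The
constants are polynomial in the order, the number of singular points,
the slopes and the growth exponents, and depend on nothing else. As an
application we bound the zeros of confluent $A$-hypergeometric
functions on any rational curve in terms of the critical values of
the phase, with constants polynomial in the volume of the Newton
polytope.
\end{abstract}

\section{Introduction}\label{sec:1}

The confluent $A$-hypergeometric functions of Adolphson \cite{A}
extend the Bessel and Airy functions to several variables. Let
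$A\subset\ZZ^n$ be a finite generating set, $\Delta$ the convex hull
of $A\cup\{0\}$ and $h_z(x)=\sum_{a\in A}z_ax^a$. For nonresonant
$c$ and non-degenerate $h_z$, Esterov and Takeuchi \cite{ET} showed
that these functions are the integrals
\begin{equation}\label{INT}
u(z)=\int_{\gamma^z}e^{h_z(x)}x^c\,
\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n}
\end{equation}
over Hien's rapid decay cycles \cite{H}. When $0\in\Int\Delta$ they
also found the expansions at infinity along generic rays, whose
exponents are the critical values of $h_z$. Such expansions describe
the oscillation of $u$ far out on a fixed ray. They give no
information at finite distance, and they are not uniform when critical
points collide or $z$ approaches the singular locus. In this paper we
show that the critical values control the oscillation everywhere.

More precisely, let $z(t)$ be a rational curve of degree $d$, let
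$\varphi_j(t)$ be the critical values along it, and let $c\in k\Delta$
be real. Put $v=\Vol_{\ZZ}(\Delta)$. For every segment $I$ on which
$h_{z(t)}$ is non-degenerate, and every cycle with
$u(z(t))\not\equiv0$, Theorem \ref{GKZ} gives
\begin{multline}\label{INTRO}
\pi\cdot\#\{\text{zeros of }u(z(t))\text{ inside }I\}\\
\le 2v\int_I\max_j|\Im d\varphi_j|
+(2nvdk)^{C}\log\Bigl(2+\int_I\max_j|d\varphi_j|\Bigr),
\end{multline}
where $C$ is an absolute constant. The same bound holds for the
variation of the argument, so it also counts zeros in complex domains.

We deduce \eqref{INTRO} from a theorem on an arbitrary operator
$L\in\CC(t)[\partial_t]$ of order $r$. Non-abelian Hodge theory
attaches to $L$ an $r$-valued algebraic one-form
$\alpha_1,\dots,\alpha_r$. We prove that $L$ factors piecewise into
first order operators whose solutions oscillate like
$\exp\int\alpha_i$. This is a form of the WKB approximation with no
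large parameter and no genericity assumption. It yields an analogue of
\eqref{INTRO} for $L$ (Theorem \ref{STURM}). It also shows that, up to
polynomial factors and a doubling of the disc, the largest number of
zeros of a solution in a disc equals one plus the size of the
differences $\alpha_i-\alpha_j$ there (Theorem \ref{DISC}).

For constant coefficients, upper bounds of this kind are due to
Tijdeman \cite{T} and Voorhoeve \cite{V}. For polynomial and Fuchsian
systems, Grigoriev \cite{G} and Binyamini-Yakovenko \cite{BY} obtained
bounds which depend on the size of the coefficients. Uniform bounds
for Fuchsian systems under conditions on the monodromy were proved by
Novikov-Yakovenko \cite{NY2} and Binyamini-Novikov-Yakovenko
\cite{BNY}. The latter gave a doubly exponential bound for Abelian
integrals, which the recent preprint \cite{X} improves to a polynomial
one. In that situation the singularities are regular and all
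$\alpha_i$ vanish. Our concern is the general case, where the
$\alpha_i$ may be arbitrarily large. Asymptotic results for large
Higgs fields are in Mochizuki \cite{M3} and, for opers of rank two, in
Ott-Swoboda-Wentworth-Wolf \cite{OSWW}.

The main step is Theorem \ref{BMO}: however large the Higgs field is,
the logarithms of the harmonic norms of the Wronskians have
polynomially bounded mean oscillation. We prove it in Section
\ref{sec:3}, after recalling harmonic metrics in Section \ref{sec:2}.
In Sections \ref{sec:4} and \ref{sec:5} we combine it with Levinson's
method \cite{L} and Voorhoeve's complex Rolle theorem. The use of the
growth of Wronskians to count zeros comes from Ilyashenko-Yakovenko
\cite{IY} and Novikov-Yakovenko \cite{NY1}, and the decomposition into
discs and long annuli follows \cite{NY2} and \cite{BNY}. Section
\ref{sec:6} treats the integrals \eqref{INT}. We have not computed the
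exponent $C$, and we do not know whether the logarithm in
\eqref{INTRO} is needed.

\section{Sabbah's and Mochizuki's results}\label{sec:2}

Let $L\in\CC(t)[\partial_t]$ have order $r\ge1$. Fix a finite set
$S\subset\PP^1$ containing $\infty$ such that all solutions are
holomorphic on $U=\PP^1\setminus S$. Apparent singularities may lie in
$U$. At $p\in S$ we use the coordinate $\tau=t-p$ or $\tau=1/t$. The
formal solutions at $p$ have a basis of the form
\begin{equation}
e^{q}\tau^{\gamma}f,\qquad q\in\tau^{-1/m}\CC[\tau^{-1/m}],\quad
f\in\CC[[\tau^{1/m}]][\log\tau].
\end{equation}
Choose $\rho_p,e_p\ge0$ such that each $q$ has a pole of order at most
$\rho_p$ and each $\Re\gamma\ge-e_p$, and set
\begin{equation}
\kappa=\sum_{p\in S}(1+\rho_p+e_p).
\end{equation}
The letter $C$ denotes an absolute constant, and $P$ a positive
quantity bounded by $(2r\kappa)^C$. Both may change at each
occurrence. For a disc $D$ we write $sD$ for the concentric disc with
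$s$ times the radius. Endomorphisms carry the Hilbert-Schmidt norm.

A Hermitian metric on a flat bundle $(H,\nabla)$ determines a
decomposition $\nabla=\nabla^u-\theta-\theta^*$, with $\nabla^u$
unitary and $\theta=\Theta\,dt$. The metric is harmonic if
$\nabla^u_{\bar t}\Theta=0$. Flatness then gives
\begin{equation}\label{HIT}
[\nabla^u_t,\nabla^u_{\bar t}]=-[\Theta,\Theta^*].
\end{equation}

\begin{theorem}\label{HARM}
(Sabbah \cite{S1}, Biquard-Boalch \cite{BB}, Mochizuki
\cite[Chapters 7 and 16]{M1})
The local system of solutions of an irreducible algebraic connection
on $U$ has a harmonic metric, unique up to a constant, which is
adapted in the following sense. Let $y_i$ be a basis of solutions in a
small sector at $p\in S$, asymptotic to a formal basis with
exponential factors $q_i$. Then the Gram matrix of the $e^{-q_i}y_i$
and its inverse are $O(|\tau|^{-\e})$ for all $\e>0$. The eigenvalues
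of $2\theta$ are algebraic one-forms, equal to $dq_i+O(d\tau/\tau)$
near $p$.
\end{theorem}

Write $L$ as a product of irreducible operators. This filters its
local system of solutions by $0=V_0\subset V_1\subset\cdots\subset V$.
We give each $H_j=V_j/V_{j-1}$ the metric of Theorem \ref{HARM} and
let $H=\bigoplus_jH_j$ be the orthogonal sum.

\begin{definition}
The spectral forms of $L$ are the eigenvalues $\alpha_i=\xi_i\,dt$
$(1\le i\le r)$ of $2\theta$ on $H$. We put
$|\alpha|=\max_i|\alpha_i|$.
\end{definition}

They depend only on the composition factors of $L$, and not on $S$.
For solutions $u_1,\dots,u_r$ we write $W_k=W(u_1,\dots,u_k)$ for the
Wronskians, with $W_0=1$. If $k=\dim V_{j-1}+l$ with
$1\le l\le\dim H_j$, the Wronskian is a linear form on the summand
\[
\det H_1\otimes\cdots\otimes\det H_{j-1}\otimes
\textstyle\bigwedge^lH_j\subset\bigwedge^kH .
\]
Extending it by zero we obtain a section $s_k\not\equiv0$ of
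$\bigwedge^kH^{\vee}$ on $U$ with $\nabla_{\bar t}s_k=0$. Call a flat
basis $y_1,\dots,y_r$ of $H$ admissible if it lists bases of
$H_1,H_2,\dots$ in this order. For lifts $u_i$ of such a basis we have
$s_k(y_1\wedge\cdots\wedge y_k)=W_k$.

\begin{lemma}\label{SK}
(i) Near $p\in S$ we have
\begin{equation}\label{GROW}
\xi_i=O(|\tau|^{-1-\rho_p}),\qquad
|s_k|=O(|\tau|^{-r^2(1+\rho_p+e_p)}).
\end{equation}
(ii) At all points of $U$ outside a discrete set, $H^{\vee}$ has an
orthonormal basis $\epsilon_1,\dots,\epsilon_r$, listing bases of
$H_1^{\vee},H_2^{\vee},\dots$ in this order, such that each $s_k$ is a
non-zero multiple of $\epsilon_1\wedge\cdots\wedge\epsilon_k$.
\end{lemma}

\begin{proof}
(i) The first bound is part of Theorem \ref{HARM}. For the second,
take a formal basis compatible with the filtration and lift it to a
small sector by the Hukuhara-Turrittin theorem. Each differentiation
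costs at most a factor $|\tau|^{-1-\rho_p}$. In the Wronskian of $k$
members, the exponential factors cancel against those in the norm.

(ii) Let $t$ be a point where the Wronskians of the $V_j$ do not
vanish. Each $y\in H_j$ has a unique lift vanishing at $t$ to order at
least $\dim V_{j-1}$. The next $\dim H_j$ derivatives of this lift
form a basis of $H_j^{\vee}$, and $s_k(t)$ is the product of the first
$k$ linear forms so obtained. Now apply the Gram-Schmidt process.
\end{proof}

In Sections \ref{sec:3}--\ref{sec:5} the behaviour at $S$ enters only
through \eqref{GROW}.

\section{Global estimates for harmonic bundles}\label{sec:3}

We write $\partial=\partial/\partial t$. Let $\sigma$ be a section of
a tensor construction on $H$ with $\nabla^u_{\bar t}\sigma=0$. Where
$\sigma\ne0$, \eqref{HIT} gives
\begin{equation}\label{BOCH}
\ddb\log|\sigma|^2=
\frac{|(\nabla^u_t\sigma)^{\perp}|^2+|\Theta^*\sigma|^2
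-|\Theta\sigma|^2}{|\sigma|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $\sigma$. The next
lemma is the usual Ahlfors-Simpson estimate, with the dependence on
the rank recorded.

\begin{lemma}\label{AHL}
At the centre of a disc of radius $\rho$, in any holomorphic
coordinate on the universal cover of $U$, we have
$|\Theta|\le Cr^2(\sup\max_i|\xi_i|+1/\rho)$, the supremum being taken
over the disc.
\end{lemma}

\begin{proof}
By \eqref{BOCH},
$\ddb\log|\Theta|^2\ge|[\Theta,\Theta^*]|^2/|\Theta|^2$. Henrici's
inequality \cite{He} gives
$|\Theta|^2-\sum|\xi_i/2|^2\le r^{3/2}|[\Theta,\Theta^*]|$. Hence
$\ddb\log|\Theta|^2\ge|\Theta|^2/(4r^3)$ wherever
$|\Theta|^2\ge\sum|\xi_i|^2$. Shrink the disc slightly and centre it
at $0$. At a maximum of $|\Theta|(\rho^2-|t|^2)$ we have
$\ddb\log|\Theta|^2\le2\rho^2(\rho^2-|t|^2)^{-2}$. So at this point
either $|\Theta|^2\le\sum|\xi_i|^2$ or
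$|\Theta|^2(\rho^2-|t|^2)^2\le8r^3\rho^2$.
\end{proof}

Let $U^{\circ}\subset U$ be the complement of the finitely many points
where distinct branches $\xi_i$ meet. On a disc in $U^{\circ}$ choose
a numbering of the branches and set
$B_j=(2\Theta-\xi_1)\cdots(2\Theta-\xi_j)$. Let $F_j$ be the
$\nabla^u$-holomorphic subbundle which agrees generically with the
image of $B_j$. Then $H=F_0\supset\cdots\supset F_r=0$, and $2\Theta$
acts on $F_{j-1}/F_j$ by $\xi_j$. Put $G_j=F_{j-1}\cap F_j^{\perp}$.
The decomposition $H=\bigoplus G_j$ is compatible with
$H=\bigoplus H_j$. With respect to it we write
\begin{equation}
\nabla^u=\nabla^0+\beta\,dt-\beta^*d\bar t,\qquad \Theta=\Lambda+N,
\end{equation}
where $\nabla^0$ and $\Lambda=\bigoplus\xi_j/2$ are block diagonal and
$\beta,N$ have zero diagonal blocks. Set $g=|\beta|^2+|N|^2$. Its
average $\tilde g$ over the $r!$ numberings is a function on
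$U^{\circ}$. Let $\mu$ be the measure on $\CC$ with density
$\tilde g$.

\begin{proposition}\label{MASS}
We have $\mu(\CC)\le P$.
\end{proposition}

\begin{proof}
Let $k_j$ be the rank of $F_j$ and $\pi_j$ the orthogonal projection
onto it. Locally $\bigwedge^{k_j}B_j=\sigma\otimes\sigma'$, where
$\sigma$ generates $\det F_j$ and $\sigma,\sigma'$ are holomorphic
eigenvectors of $\Theta$. For an eigenvector the numerator of
\eqref{BOCH} equals
$|(\nabla_t^u\sigma)^\perp|^2+|(\Theta^*\sigma)^\perp|^2$. Therefore
\[
\ddb\log|\textstyle\bigwedge^{k_j}B_j|^2\ge
|(1-\pi_j)\beta\pi_j|^2+|(1-\pi_j)N^*\pi_j|^2 .
\]
The non-zero blocks of $\beta$ and $N^*$ map some $G_i$ to some $G_j$
with $j<i$, so each occurs on the right for some $j$. Let $\Psi$ be
the average of $\sum_j\log|\bigwedge^{k_j}B_j|$ over the numberings.
Then $2\ddb\Psi\ge\tilde g$ on $U^\circ$.

The function $\Psi$ is locally bounded above on $U$. By \eqref{GROW}
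and Lemma \ref{AHL}, $\Psi\le r^3(1+\rho_p)\log|\tau|^{-1}+O(1)$ near
$p\in S$. Thus $\Psi+r^3\sum_{p\ne\infty}(1+\rho_p)\log|t-p|$ extends
to a subharmonic function on $\CC$ which is at most
$r^3\kappa\log|t|+O(1)$ at infinity. Its Riesz mass is at most
$r^3\kappa$.
\end{proof}

\begin{theorem}\label{BMO}
Put $f_k=\log|s_k|$. For every disc $D\subset\CC$, the mean of
$|f_k-(f_k)_D|$ over $D$ is at most $P$. Here $(f_k)_D$ is the mean of
$f_k$ over $D$.
\end{theorem}

\begin{proof}
Fix a local numbering. The unitary connection
$\nabla^1=\nabla^0+\Lambda\,dt-\Lambda^*d\bar t$ has the same
curvature as $\nabla^0$, because $\Lambda$ is a holomorphic scalar on
each block. The diagonal blocks of $[\Theta,\Theta^*]$ are those of
$[N,N^*]$. So by \eqref{HIT} this curvature has norm at most $Cg$.
Note that $\Lambda$ does not occur in this bound.

The equation $\nabla_{\bar t}s_k=0$ reads
$\nabla^1_{\bar t}s_k=Qs_k$, where $Q$ is induced by $\beta^*+N^*$.
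Put $e=s_k/|s_k|$ and $X=\langle Qe,e\rangle$. Then
$|X|^2\le|Qe|^2\le Cr^2g$, and
\[
\langle\nabla^1_{\bar t}e,e\rangle=X-\bar\partial f_k,\qquad
\langle\nabla^1_te,e\rangle=-\bar X+\partial f_k .
\]
Apply $\partial$ to the first identity and $\bar\partial$ to the
second, and subtract. We get
\[
2\Re\partial X-2\ddb f_k=
\langle[\nabla^1_t,\nabla^1_{\bar t}]e,e\rangle
+|(Qe)^\perp|^2-|(\nabla^1_te)^\perp|^2\le Cr^2g .
\]
At a zero of $s_k$ the function $X$ extends smoothly and $\ddb f_k$
has a positive atom. Averaging over the numberings, we obtain
\begin{equation}\label{DIST}
\ddb f_k\ge\Re\partial\tilde X-Cr^2\tilde g\quad\text{on }U^\circ,
\qquad \|\tilde X\|_{L^2(\CC)}\le P .
\end{equation}

By the Fourier transform there is a real function $w$ on $\CC$ with
$\ddb w=\Re\partial\tilde X$ and $\|dw\|_{L^2}\le P$. By the
Poincar\'e inequality its mean oscillation on every disc is at most
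$P$. Moreover its mean oscillation on dyadic annuli tends to zero at
each point of $\PP^1$. Hence the means of $|w|$ on these annuli are
$o(\log|\tau|^{-1})$.

Let $w'$ be the multiple of $\int\log(|t-\zeta|/(1+|\zeta|))\,
d\mu(\zeta)$ with $\ddb w'=Cr^2\tilde g$, and set
\[
\Phi=f_k-w+w'+r^2\sum_{p\ne\infty}(1+\rho_p+e_p)\log|t-p| .
\]
By \eqref{DIST}, $\Phi$ is subharmonic on $U^\circ$. By \eqref{GROW}
and the mean value inequality, $\Phi\le o(\log|\tau|^{-1})$ at each
point of $\CC\setminus U^\circ$, and $\Phi\le P\log|t|$ near infinity.
So $\Phi$ is, up to a constant, the logarithmic potential of a measure
of mass at most $P$. The mean oscillation of $\log|t-\zeta|$ on any
disc is at most $C$. Hence $\Phi$, $w'$ and the last sum all have mean
oscillation at most $P$, and so does $f_k$.
\end{proof}

\section{Uniform factorizations of differential operators}
\label{sec:4}

\subsection{Preliminary results}

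A holomorphic function $F\not\equiv0$ on a disc $D$ of radius $\rho$
has index at most $B$, where $B\ge1$, if
$\sup_D|F|\le e^B\sup_{D/4}|F|$. The inequalities of Jensen and
Borel-Carath\'eodory give the following standard facts (cf.\
\cite{IY}). There are at most $CB$ zeros $\zeta$ in $\frac78D$, and
\begin{equation}\label{LOGD}
\Bigl|\frac{F'}{F}-\sum_\zeta\frac1{t-\zeta}\Bigr|\le\frac{CB}\rho
\qquad\text{on }\tfrac34D .
\end{equation}
Consequently $|F|\ge(\e/2)^{CB}\sup_D|F|$ at points of $\frac34D$ at
distance at least $\e\rho$ from these zeros, for $0<\e<1$. For a
segment $J$ put
\begin{equation}
\Var_J(F)=\int_J|\Im d\log F| .
\end{equation}
By \eqref{LOGD}, $\Var_J(F)\le CB$ if $J\subset\frac34D$.

A basis $u_1,\dots,u_r$ of solutions factors $L$ as follows. For a
solution $u$ and $0\le k<r$ put
$u^{[k]}=W(u_1,\dots,u_k,u)/W_{k+1}$. Then $u=W_1u^{[0]}$, the
function $u^{[r-1]}$ is constant, and Jacobi's identity gives
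\begin{equation}\label{JAC}
(u^{[k-1]})'=\frac{W_{k-1}W_{k+1}}{W_k^2}\,u^{[k]}\qquad(1\le k<r).
\end{equation}

Fix $\e_0=(2r)^{-C}$, with $C$ large enough for the proof of
Proposition \ref{WKB}.

\begin{lemma}\label{ZSET}
There is a non-empty set $Z\subset\CC$ of at most $P$ points,
containing $\CC\setminus U^\circ$, with the following properties. Put
$\delta(t)=\dist(t,Z)$.

(i) If $\xi$ is a branch of some $\xi_i$ or $\xi_i-\xi_j$, and
$\xi\not\equiv0$, then $\xi$ has no zero outside $Z$ and
$|\xi'/\xi|\le P/\delta$.

(ii) The disc of centre $t$ and radius $\delta(t)/4$ has
$\mu$-measure at most $\e_0$.
\end{lemma}

\begin{proof}
By \eqref{GROW}, each $\xi$ satisfies a monic equation whose
coefficients have poles bounded by a common divisor of degree at most
$P$. So a non-constant $\xi$ takes each value at most $P$ times. We
put in $Z$ the point $0$, the finite points of $S$ and the zeros of
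all the $\xi$. On the disc of radius $\delta(t)$ about $t$ the function
$\log\xi$ is holomorphic. By Bloch's theorem its image contains a disc
of radius $\delta(t)|\xi'(t)/\xi(t)|/C$. The bound on the valence of
$\xi$ forces this radius to be at most $P$, which is (i).

Now choose successively disjoint discs of measure greater than $\e_0$.
At each step take one whose radius is at most twice the infimum of the
available radii. By Proposition \ref{MASS} this stops after at most
$P$ steps, and we add the centres to $Z$. Any disc of radius $\rho$
and measure greater than $\e_0$ meets a chosen disc of radius at most
$2\rho$. This gives (ii).
\end{proof}

\subsection{The case of small discs}

\begin{proposition}\label{WKB}
There is $P_0$ with $4\le P_0\le P$ having the following property. For
$t_0\notin Z$ let $D(t_0)$ be the disc of centre $t_0$ and radius
$\delta(t_0)/P_0$. On it there are a numbering of the forms
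$\alpha_i=d\phi_i$ and a basis of solutions such that
\begin{equation}
W_k=e^{\phi_1+\cdots+\phi_k}E_k\qquad(1\le k\le r),
\end{equation}
where each $E_k$ has index at most $P$ on $D(t_0)$.
\end{proposition}

\begin{proof}
Put $\eta=1/(4r^2)$. By Lemma \ref{ZSET} there is a disc about $t_0$,
of radius $\delta(t_0)/P$ and measure at most $\e_0$, on which each
$\xi$ of that lemma satisfies $|\xi/\xi(t_0)-1|\le\eta/2$. Rescale it
to the unit disc and normalize $\phi_i(0)=0$. Fewer than $r^2/2$ lines
through $0$ are annihilated by the real part of a non-zero
$(\alpha_i-\alpha_j)(0)$. After a rotation the real axis makes an
angle greater than $2\eta$ with all of them. Then the numbers
$\Re(e^{i\vartheta}\xi_j(t))$ are ordered in the same way for all
$|t|<1$ and $|\vartheta|\le\eta$.

Choose a decomposition $H=\bigoplus G_j$ for which the integral of $g$
over the disc is at most $\e_0$. Flat sections satisfy
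\begin{equation}\label{FLAT}
\nabla^0y=(\Re\alpha+\omega)y,
\end{equation}
where $\Re\alpha$ is the block diagonal part of $\theta+\theta^*$, and
$\omega$ has trace zero and $|\omega|^2\le Cg$.

Let $t_-,t,t_+$ be independent and uniformly distributed in the discs
of radius $\eta/10$ about $-1/2,0,1/2$. Call the middle disc $D'$. A
fixed convex combination of two of these points has density at most
$C\eta^{-2}$ and lies in a disc of radius $\eta/10$. So the expected
integral of $|\omega|$ along each side of the triangle is at most
$C\sqrt{\e_0}/\eta$. By the choice of $\e_0$ we can fix $t_\pm$ so
that $\int_{t_-}^{t_+}|\omega|\le1/(20r)$ and so that
\[
\psi(t)=r\int_{t_-}^t|\omega|+r\int_t^{t_+}|\omega|
\]
has mean at most $1$ on $D'$. All these segments make an angle less
than $\eta$ with the real axis.

Along $[t_-,t_+]$ take a $\nabla^0$-parallel orthonormal frame $e_i$
compatible with both decompositions of $H$. Number it so that $e_i$
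belongs to $\alpha_i$ and $\Re\xi_1\ge\cdots\ge\Re\xi_r$. Following
Levinson, we seek a flat section $y_i=e^{\Re\phi_i}\sum_j\chi_je_j$,
where $\chi=(\chi_j)$ solves
\[
\chi_j(t)=\delta_{ij}+\int_{t_{ij}}^t
e^{\Re(\phi_j-\phi_i)(t)-\Re(\phi_j-\phi_i)(t')}(\omega\chi)_j(t').
\]
Here $t_{ij}=t_-$ for $j\ge i$ and $t_{ij}=t_+$ for $j<i$. The
exponentials are at most $1$, so the integral operator has norm at
most $1/(10r)$. We obtain flat sections $y_i$, each in a single
summand of $\bigoplus H_j$, with
$|e^{-\Re\phi_i}y_i-e_i|\le1/(9r)$ on $[t_-,t_+]$.

For $t\in D'$ we integrate \eqref{FLAT} on exterior powers, starting
from $t_-$ in the first line below and from $t_+$ in the second. The
ordering of the $\Re\alpha_i$, and $\operatorname{tr}\omega=0$ for the
third line, give
\begin{align*}
|y_1\wedge\cdots\wedge y_i|&\le
2\exp\Bigl(\Re(\phi_1+\cdots+\phi_i)+r\int_{t_-}^t|\omega|\Bigr),\\
|y_i\wedge\cdots\wedge y_r|&\le
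2\exp\Bigl(\Re(\phi_i+\cdots+\phi_r)+r\int_t^{t_+}|\omega|\Bigr),\\
|y_1\wedge\cdots\wedge y_r|&\ge
\tfrac12\exp\Re(\phi_1+\cdots+\phi_r).
\end{align*}
Since $|y_i|\,|y_1\wedge\cdots\wedge y_r|\le
|y_1\wedge\cdots\wedge y_i|\,|y_i\wedge\cdots\wedge y_r|$, we obtain
\begin{equation}\label{FRAME}
|e^{-\phi_i}y_i|\le8e^{\psi}\qquad\text{on }D'.
\end{equation}

By Theorem \ref{BMO} there is $t_1\in\frac18D'$, satisfying Lemma
\ref{SK} (ii), with $\psi(t_1)\le C$ and $f_k(t_1)\ge(f_k)_{D'}-P$ for
all $k$. The matrix $(\epsilon_k(e^{-\phi_i}y_i))_{i,k}$ at $t_1$ has
entries at most $C$ and determinant at least $1/2$ in modulus. Expand
repeatedly along the last column. This shows that, after renumbering
the $y_i$, all leading principal minors have modulus at least
$(Cr)^{-r}$. As $\epsilon_k(y_i)=0$ unless the two belong to the same
$H_j$, the new numbering is admissible. Lift the $y_i$ to solutions.
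Then
\[
\log|E_k(t_1)|\ge(f_k)_{D'}-P .
\]
On the other hand $\log|E_k|\le f_k+r(\log8+\psi)$ on $D'$ by
\eqref{FRAME}. Since $\log|E_k|$ is subharmonic, Theorem \ref{BMO}
gives $\log|E_k|\le(f_k)_{D'}+P$ on $\frac12D'$. We take
$D(t_0)=\frac12D'$.
\end{proof}

\subsection{The case of long annuli}

Near a cluster of points of $Z$ the number of discs $D(t_0)$ needed to
cover a segment is unbounded. There we use a flag which is stable
under the monodromy. The following lemma allows this change of flag.

\begin{lemma}\label{ALL}
Suppose that for some basis of solutions on a disc $D$, all $W_k$ have
index at most $P$. Then the Wronskian of every subspace of solutions
has index at most $P$ on $\frac12D$.
\end{lemma}

\begin{proof}
Let $D$ be the unit disc and scale the basis so that $\sup_D|W_k|=1$.
Choose a circle about $0$ of radius in $[5/8,3/4]$, and a chord of it
through a point $t_1$ with $|t_1|\le1/16$, both at distance at least
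$1/P$ from the zeros of all $W_k$. Near them $|W_k|\ge e^{-P}$. We
integrate \eqref{JAC} along the chord and the circle, and use the
maximum principle. For every solution this gives
\[
\sup\nolimits_{\frac58D}|u|\le e^P\max_{j<r}|u^{(j)}(t_1)| .
\]
Hence there is a basis $v_i=(t-t_1)^i+O((t-t_1)^r)$, $0\le i<r$,
bounded by $e^P$ on $\frac58D$. Put $K=(2r)^{Cr^2}$. There is $\rho_0$
with $e^{-P}\le\rho_0<1/16$ such that
$|\rho^{-i}v_i(t_1+\rho x)-x^i|\le1/K$ for $\rho\le\rho_0$ and
$|x|\le2$.

Let $p_I$ be the Pl\"ucker coordinates of a subspace in this basis,
with $\max|p_I|=1$, and let $W$ be the corresponding Wronskian. Then
$|W|\le e^P$ on $\frac12D$. Put $|I|=\sum_{i\in I}i$. The function
$\log\max_I|p_I|\rho^{|I|}$ of $\log\rho$ is convex and piecewise
linear, with at most $r^2$ breaks. So there are
$\rho\in[e^{-P},\rho_0]$ and $I$ such that $I$ gives the maximum on
all of $[\rho/K,K\rho]$. If $J$ differs from $I$ in one element then
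$|J|\ne|I|$, and thus $|p_J|\rho^{|J|}\le|p_I|\rho^{|I|}/K$.

In the variable $x$, our subspace therefore has a basis
$x^i+O(r2^r/K)$, $i\in I$. The Wronskian of these monomials at $x=1$
is a non-zero integer. It follows that
$|W(t_1+\rho)|\ge\frac12|p_I|\rho^{|I|}\ge\frac12\rho^{r^2}\ge e^{-P}$.
\end{proof}

In the next proposition the origin of the $t$-line is arbitrary.

\begin{proposition}\label{ANN}
There is $P_1$ with $2\le P_1\le P$ having the following property.
Suppose that the annulus $e^{-P_1}R_1<|t|<e^{P_1}R_2$ contains no
point of $Z$ and surrounds at least one.

(i) On $R_1\le|t|\le R_2$ we have $t\xi_i=c_it^{\nu_i}(1+\e_i(t))$,
where $c_i\in\CC$, $|\e_i|\le1/10$ and $\nu_i$ is rational with
denominator at most $r$.

(ii) Suppose also that $m(t)=\max_i|c_i||t|^{\nu_i}\le1$ there. Then
for some basis of solutions, each $W_k$ has at most $P$ zeros on
$J=[R_1,R_2]$ and $\Var_J(W_k)\le P(1+\int_J|\alpha|)$.
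\end{proposition}

\begin{proof}
(i) A branch $\xi_i\not\equiv0$ is a single-valued function of
$t^{1/l}$ for some $l\le r$. By Lemma \ref{ZSET},
$|t\xi_i'/\xi_i|\le P$ on the annulus with $P_1$ replaced by $P_1-1$.
The constant term of the Laurent series of $t\xi_i'/\xi_i$ lies in
$\frac1l\ZZ$. By the Cauchy estimates the other terms contribute at
most $Pe^{-P_1/r}$ to $\log\xi_i$ on $R_1\le|t|\le R_2$. We choose
$P_1$ to make this small.

(ii) Take a basis in which the monodromy around the annulus is
triangular, and let $W=W_k$. The monodromy multiplies $W$ by a number
$\varpi$, which is a product of eigenvalues of the monodromy of $H$.
Put $l_0=\log(R_2/R_1)$. As $m$ is convex in $\log|t|$, it is at most
$Cl_0^{-1}\int_J|\alpha|$ on the middle half of the annulus. Apply
Lemma \ref{AHL} in the coordinate $\log t$, to discs of radius $l_0/4$
centred on the middle circle. Integrating $|\theta|$ around that
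circle, we get
\begin{equation}\label{MON}
l_0\bigl|\log|\varpi|\bigr|\le P\Bigl(1+\int_J|\alpha|\Bigr).
\end{equation}

For $|t_0|=R_1$ or $R_2$ we have $|t_0|/2\le\delta(t_0)\le2|t_0|$, so
the $\phi_i$ vary by at most $C$ on $D(t_0)$. By Proposition \ref{WKB}
and Lemma \ref{ALL}, $W$ has index at most $P$ on $\frac12D(t_0)$.
Cover the two circles by at most $P$ of the discs $\frac14D(t_0)$. By
\eqref{LOGD} we find a slightly larger annulus on whose boundary
$|tW'/W|\le P$. By the argument principle $W$ has at most $P$ zeros
$\zeta$ in it. The function
\[
Y=\frac{tW'}{W}-\sum_\zeta\frac{t}{t-\zeta}
\]
is single-valued and holomorphic there. We may choose the boundary at
distance at least $|t|/P$ from the zeros, and then $|Y|\le P$. If
$Y_0$ is its constant Laurent coefficient, then
$|Y-Y_0|\le P(R_1/t+t/R_2)$ on $J$. Moreover
$2\pi\Im Y_0=-\log|\varpi|$, since each $t/(t-\zeta)$ has mean $0$ or
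$1$ on a circle. Finally $\Var_J(t-\zeta)\le\pi$. Together with
\eqref{MON} this bounds $\Var_J(W)$.
\end{proof}

\section{Zeros of solutions}\label{sec:5}

For a closed segment $I\subset U$, let $\N(u;I)$ be the number of
zeros of $u$ in its interior, counted with multiplicity, and set
\begin{equation}
\ell(I)=1+\int_I\min\Bigl(|\alpha|,\frac{|dt|}{\delta(t)}\Bigr)
\le1+\int_I|\alpha| .
\end{equation}

\begin{theorem}\label{STURM}
For every closed segment $I\subset U$ and every solution
$u\not\equiv0$ of $L$,
\begin{equation}\label{MAIN}
\Var_I(u)+\pi\N(u;I)\le2\sum_{i=1}^r\int_I|\Im\alpha_i|+P\,\ell(I).
\end{equation}
If the $\alpha_i$ are differentials of algebraic functions, then
$\ell(I)\le P\log(2+\int_I|\alpha|)$.
\end{theorem}

\begin{proof}
When a parallel translate $I'$ of $I$ tends to $I$, the limit of
$\Var_{I'}(u)$ is at least the left side of \eqref{MAIN}, and the
right side is continuous. So it suffices to bound $\Var_I(u)$ when the
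line through $I$ avoids $Z$.

We use Voorhoeve's inequality $\Var_J(F)\le\Var_J(F')+\pi$, valid if
$FF'\ne0$ on $J$. For $J\subset\RR$ it follows by integrating
$|(\arg F)'|\le|(\arg F')'|-\vartheta'$, where
$\vartheta=|\operatorname{Arg}(F'/F)|\in[0,\pi]$. Apply it to
$u^{[0]},u^{[1]},\dots$ until a constant is reached. By \eqref{JAC},
after a small translation of $J$ and a passage to the limit, we obtain
\begin{equation}\label{ROLLE}
\Var_J(u)\le\pi r+2\sum_k\Var_J(W_k/W_{k-1})
+4\pi\sum_k\#\{\text{zeros of }W_k\text{ on }J\}.
\end{equation}
If $J\subset\frac12D(t_0)$, Proposition \ref{WKB} bounds this by
$2\sum\int_J|\Im\alpha_i|+P$. As $\delta$ is $1$-Lipschitz, any
segment $J$ can be cut into at most $1+P\int_J|dt|/\delta$ such
pieces. Hence
\begin{equation}\label{THICK}
\Var_J(u)\le2\sum_i\int_J|\Im\alpha_i|
+P\Bigl(1+\int_J\frac{|dt|}\delta\Bigr).
\end{equation}

Project $Z$ orthogonally to the line through $I$. Cut $I$ at the
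projected points and at the midpoints between consecutive ones. On
each of the at most $P$ parts, after a Euclidean motion, we have
$t\ge0$ and $\delta(t)\ge t$. The points with
$|\log(t/|\zeta|)|\le P_1$ for some $\zeta\in Z$ form at most $P$
intervals, on which $\int dt/\delta\le P$. There we use \eqref{THICK}.

Let $J=[R_1,R_2]$ be one of the at most $P$ remaining intervals. If no
$\zeta\in Z$ has $|\zeta|<R_1$, then $\int_Jdt/\delta\le1$ and
\eqref{THICK} applies again. Otherwise we are in the situation of
Proposition \ref{ANN}, and $t\le\delta(t)\le2t$ on $J$. By convexity
$J_0=\{t\in J\mid m(t)\le1\}$ is an interval, possibly empty. On
$J\setminus J_0$ we have $dt/\delta\le C|\alpha|$, and we use
\eqref{THICK}. On $J_0$ we have $|\alpha|\le C\,dt/\delta$, and we use
\eqref{ROLLE} with Proposition \ref{ANN} (ii). In every case the error
is at most $P\ell(J)$. Summing gives \eqref{MAIN}.

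Suppose that the $\alpha_i$ have algebraic primitives. In Proposition
\ref{ANN} (i) we cannot have $c_i\ne0$ and $\nu_i=0$, since $\alpha_i$
would then have a non-zero period. So $|\nu_i|\ge1/r$ whenever
$c_i\ne0$, and
\[
\int_J\min(1,|c_i|t^{\nu_i})\frac{dt}t\le
r+r\log\Bigl(1+\int_J|c_i|t^{\nu_i}\frac{dt}t\Bigr).
\]
The other intervals contribute at most $P$ to $\ell(I)$. This proves
the last assertion.
\end{proof}

For a disc $D\subset U$ of radius $\rho$, let $\N(D)$ be the supremum
of the number of zeros in $D$ of a non-zero solution, and put
$\sigma(D)=\rho\sup_D\max_{i,j}|\xi_i-\xi_j|$.

\begin{theorem}\label{DISC}
For every disc $D\subset U$ we have
\begin{equation}
\N(\tfrac12D)\le P(1+\sigma(D)),\qquad
\sigma(\tfrac12D)\le P(1+\N(D)).
\end{equation}
\end{theorem}

\begin{proof}
Put $\alpha_0=\frac1r\sum\alpha_i$. Multiply all solutions by
$\exp(-\int\alpha_0)$, and their norms by the modulus of this
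function. The metric stays harmonic, the $|s_k|$ do not change, and
$\alpha_i$ becomes $\alpha_i-\alpha_0$. So \eqref{GROW}, and hence
Theorem \ref{STURM}, remain valid. The first inequality follows from
the argument principle on a square lying between $\frac12D$ and $D$.

For the second, choose a circle between $\frac12D$ and $\frac34D$,
concentric with them, at distance at least $\rho/P$ from $Z$. By the
maximum principle it contains a point $t_0$ where $\max|\xi_i-\xi_j|$
is at least its supremum on $\frac12D$. Apply Proposition \ref{WKB} at
$t_0$. Put $\e=1/(Cr)$ with $C$ large. By \eqref{LOGD} and Lemma
\ref{ZSET}, $D\cap D(t_0)$ contains a disc of radius $\rho/P$ on which
each $E_k$ and each $\xi_i-\xi_j$ is constant up to a factor
$1+O(\e)$. Rescale it to the unit disc. Then
$M=\max|\xi_i(0)-\xi_j(0)|\ge\sigma(\frac12D)/P$, and we may assume
$M\ge Cr^4$. There is $k\ge2$ with $|\xi_k(0)-\xi_j(0)|\ge M/(2r)$ for
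all $j<k$, since otherwise every $|\xi_k(0)-\xi_1(0)|$ would be less
than $M/2$.

Starting with $u^{[k-1]}=1$, we solve \eqref{JAC} downwards so that
$u^{[j-1]}$ is close to a constant multiple of $e^{\phi_k-\phi_j}$. At
each step we need a primitive of $e^\phi G$ on a disc $|t|\le R$. Here
$\phi=\phi_k-\phi_j$, $\phi'=\Xi(1+O(\e))$ with $|\Xi|\ge M/(2r)$, and
$|G-1|\le1/5$. Let $t_*$ minimize $\Re(\Xi t)$ on $|t|=R-1/(4r)$. For
$|t|\le R-1/(2r)$, the function $\Re\phi$ increases along $[t_*,t]$ at
a rate at least $|\Xi|/(16r)$. By the Cauchy estimates, the primitive
\[
e^\phi\frac G{\phi'}-\int_{t_*}^te^\phi\Bigl(\frac G{\phi'}\Bigr)'dt
\quad\text{equals}\quad
\frac{e^\phi}{\Xi}\bigl(G+O(\e+r^3/M)\bigr).
\]
There are fewer than $r$ steps, so the total relative error is at most
$1/10$. We obtain a solution $u$ such that, for a constant $b$,
\[
|\log(u/u_1)-b-(\phi_k-\phi_1)|\le1/5\qquad(|t|\le1/2).
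\]
By Rouch\'e's theorem $\log(u/u_1)$ takes every value in a disc of
radius $M/(8r)$. Hence some non-zero solution $u-b'u_1$ has at least
$M/(Cr)$ zeros in $D$.
\end{proof}

\section{Zeros of confluent $A$-hypergeometric functions}\label{sec:6}

We return to the notation of Section \ref{sec:1} and put
$T=(\CC^*)^n$. For a face $\Gamma$ of $\Delta$ let
$h_z^\Gamma=\sum_{a\in A\cap\Gamma}z_ax^a$. Let $\Omega$ be the set of
non-degenerate $z$, that is, those for which $h_z^\Gamma$ has no
critical point in $T$ whenever $0\notin\Gamma$. Let $k\ge1$ be an
integer and $c\in k\Delta$. If $0\in\Int\Delta$, this allows every
$c\in\RR^n$.

Let $\LL$ be the local system of $x^c$. For $z\in\Omega$ the rapid
decay homology is $H_*(T,\{\Re h_z\le b\};\LL)$ with $b\ll0$. Its
classes are represented by semi-algebraic locally finite cycles on
which $\Re h_z$ is proper and bounded above. It is dual to twisted de
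Rham cohomology. For every $c$ it is concentrated in degree $n$, and
it forms a local system $\CH$ of rank $v$ on $\Omega$. For these facts
see \cite{AS}, \cite{H}, \cite{HR}, \cite[Sections 3 and 4]{ET} and
\cite[Chapter 3]{FJ}.

Let $z_a(t)=p_a(t)/p(t)$, with polynomials of degree at most $d$,
where $d\ge1$. We assume that
$U=\{t\in\CC\mid p(t)\ne0,\ z(t)\in\Omega\}$ is not empty. Let
$\varphi_j(t)$ be the algebraic functions given by the critical values
on $T$ of the $h_{z(t)}^\Gamma$ with $0\in\Gamma$. If
$0\in\Int\Delta$, these are just the critical values of $h_{z(t)}$. In
general they are the roots in $w$ of the principal determinant of
$h_{z(t)}-w$, which has degree $(n+1)v$ in the coefficients
\cite[Chapter 10]{GKZ}. So their poles have order at most $(n+1)vd$.
Away from these values $h_{z(t)}$ is a locally trivial fibration. In
this section $P$ denotes a quantity bounded by $(2nvdk)^C$.

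\begin{theorem}\label{GKZ}
Let $u(t)\not\equiv0$ be the restriction to the curve $z(t)$ of an
integral \eqref{INT}. For every closed segment $I\subset U$,
\[
\Var_I(u)+\pi\N(u;I)\le2v\int_I\max_j|\Im d\varphi_j|
+P\log\Bigl(2+\int_I\max_j|d\varphi_j|\Bigr).
\]
For every disc $D\subset U$ of radius $\rho$, the number of zeros of
$u$ in $\frac12D$ is at most
$P(1+\rho\sup_D\max_{i,j}|\varphi_i'-\varphi_j'|)$.
\end{theorem}

To apply Section \ref{sec:5} we have to bound $\kappa$ and identify
the spectral forms. Only exponents matter for $\kappa$, so from here
on implied constants may depend on all the data, except where stated.

\subsection{Growth at the singular points}

For a facet $\Gamma\not\ni0$, let $R_\Gamma(z)$ be the
$(A\cap\Gamma)$-resultant of the $n$ polynomials
$x_i\partial h_z^\Gamma/\partial x_i$ \cite[Chapter 8]{GKZ}. It has
degree at most $nv$. There are at most $v$ such facets, and
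$\Omega=\{\prod R_\Gamma\ne0\}$. Thus $S=\PP^1\setminus U$ has at most
$P$ points. Set
\[
\epsilon(z)=\min_\Gamma
\frac{|R_\Gamma(z)|}{(1+|z|)^{\deg R_\Gamma}},\qquad
m(x)^2=\sum_{a\in A\cup\{0\}}|x^a|^2,\qquad \eta=\frac1{2(n+1)v}.
\]

\begin{lemma}\label{FLOW}
There is a constant $C_A$, depending only on $A$, with the following
property. For $z\in\Omega$ and $b_-<b_+$ put
\begin{gather*}
R=\bigl(C_A(1+|b_-|+|b_+|)/\epsilon(z)\bigr)^{1/\eta},\\
Y=\{\Re h_z\le b_+\},\qquad
Y'=\{\Re h_z\le b_-\}\cup(Y\cap\{m\le R\}).
\end{gather*}
Then $H_*(Y,Y';\LL)=0$.
\end{lemma}

\begin{proof}
In this proof implied constants depend only on $A$. For a facet
$\Gamma\not\ni0$ let $\nu_\Gamma$ be the linear form equal to $1$ on
$\Gamma$. It is at most $1-1/v$ on $A\setminus\Gamma$.

Suppose that $m(x)$ is large, and let $m_0=\max_A|x^a|$. We claim that
$B=\{a\in A\mid|x^a|\ge m_0^{1-\eta}\}$ lies in a facet
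$\Gamma\not\ni0$. Otherwise, let $a_0$ be the barycentre of an affine
basis of $B$. Then $\nu_\Gamma(a_0)\le1-2\eta$ for all such $\Gamma$,
so $a_0\in(1-2\eta)\Delta$. This gives $|x^{a_0}|\le m_0^{1-2\eta}$,
which contradicts the definition of $B$.

Fix such a $\Gamma$. We can make all $x_i\partial h_z^\Gamma/\partial
x_i$ vanish at $x$ by changing the coefficient of the largest monomial
in each, and then the resultant vanishes. Hence the gradient of
$h_z^\Gamma$ in logarithmic coordinates is at least a constant times
$\epsilon(z)(1+|z|)m$. The other monomials contribute
$O((1+|z|)m^{1-\eta})$. So the same bound holds for $h_z$ when
$m\ge R/2$.

The invariant vector field $X_0$ with $X_0x^a=-\nu_\Gamma(a)x^a$
satisfies
\[
X_0\log m=-1+O(m^{-\eta}),\qquad
X_0\Re h_z=-\Re h_z+O((1+|z|)m^{1-\eta}).
\]
On $\{m\ge R/2,\ b_--1\le\Re h_z\le b_++1\}$ a correction of size
$O(1/C_A)$ in the gradient direction gives a vector $X$ with
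$X\Re h_z=0$ and $X\log m\le-1/2$. We glue these by a partition of
unity and cut off in $m$ and $\Re h_z$. The resulting field is
bounded, hence complete. Its flow preserves $Y$ and $Y'$ and carries
each compact subset of $Y$ into $Y'$.
\end{proof}

For $\lambda>0$ let $\E_\lambda$ be the Gauss-Manin connection on $U$
of $x^ce^{\lambda h_{z(t)}}$. Its local system of solutions is $\CH$,
for every $\lambda$.

\begin{proposition}\label{STOKES}
Let $p\in\PP^1$. On a generic ray tending to $p$ there is a basis
$\gamma_i$ of $\CH$, together with branches $\varphi_{j(i)}$, such
that:

(i) for every $\lambda>0$ the basis splits the Stokes filtration of
$\E_\lambda$, and the exponential factor of $\gamma_i$ is the polar
part of $\lambda\varphi_{j(i)}$;

(ii) the integral \eqref{INT} over $\gamma_i$ is
$O(|\tau|^{-P}e^{\Re\varphi_{j(i)}})$.
\end{proposition}

\begin{proof}
Write $h=h_{z(t)}$. Take small discs $D_j$ about the $\varphi_j$ and
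join points $w_j\in\partial D_j$ to the far left by disjoint paths. By
excision $\CH_t=\bigoplus_jH_n(h^{-1}D_j,h^{-1}w_j;\LL)$. By generic
topological triviality the dimensions $\mu_j$ of the summands are
locally constant for small $\tau\ne0$. Hence $\sum\mu_j\varphi_j$ is
single-valued. By Hardt's theorem \cite[Chapter 9]{BCR} we get a flat
basis on the ray with $\mu_j$ members attached to $\varphi_j$, each
represented in $\{\Re h\le\Re\varphi_j+1\}$ for all small $\tau$.

Fix one member, attached to $\varphi$. Apply Lemma \ref{FLOW} with
$b_+=\Re\varphi+1$ and $b_-=b_+-1/|\tau|$. Since
$\epsilon(z(t))^{-1}=O(|\tau|^{-2nvd})$, we have $R=O(|\tau|^{-P})$.
By Hardt's theorem again, our class is represented by a semi-algebraic
family of cycles in $Y'$ on which $\Re h$ is proper. By the
{\L}ojasiewicz inequality, all $|x_i|^{\pm1}$ are bounded on them by
some power of $(2+|\Re h|)/|\tau|$. By the Cauchy-Crofton formula
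their volume in logarithmic coordinates is uniformly bounded in each
dyadic box. So the part where $\Re h\ge b$, for $b\le b_+$, has volume
$O(\log^n((2+|b|)/|\tau|))$.

On the part where $\Re h>b_-$ we have $|x^c|\le m^k\le R^k$. The rest
contributes $O(|\tau|^{-M}e^{b_-})$ for some $M$, which is negligible.
This proves (ii).

In the same way the period of every section of $\E_\lambda$ over
$\gamma_i$ is $O(|\tau|^{-M}e^{\lambda\Re\varphi_{j(i)}})$ for some
$M$. Let $q_i$ be the exponential factors of $\E_\lambda$ and $q_i'$
the polar parts of the $\lambda\varphi_{j(i)}$, both listed in
increasing order of growth on the ray. We have shown $q_i\le q_i'$.
The sum $\sum(q_i'-q_i)$ is a polynomial in $1/\tau$ without constant
term, and does not depend on the ray. Its real part is eventually
non-negative on all generic rays, so it is zero. Hence $q_i=q_i'$ for
all $i$, which proves (i).
\end{proof}

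\subsection{The spectral forms}

For tame functions the following statement belongs to $tt^*$ geometry;
see Cecotti-Vafa \cite{CV}, Sabbah \cite{S2} and Mochizuki \cite{M2}.
We derive it from three results of \cite{M1}, all taken in the
$\sqrt{-1}\RR$-wild category, which corresponds to adapted metrics.

\begin{enumerate}
\item[(a)] Wild harmonic bundles correspond, by minimal extension, to
polarized wild pure twistor $\mathcal D$-modules with strict support
(Chapter 19).
\item[(b)] Projective direct images of such modules are strict and
again polarized, wild and pure (Chapter 18).
\item[(c)] On a curve, the connection underlying the twistor module at
parameter $1$ is obtained from the connection to which the metric is
adapted by halving all exponential factors. The local system and the
Stokes filtrations are unchanged (Chapter 11).
\end{enumerate}

\begin{proposition}\label{SPEC}
If $c$ is rational, each spectral form of each composition factor of
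$\E_1$ is one of the $d\varphi_j$.
\end{proposition}

\begin{proof}
We may shrink $U$. Consider $(t,h):U\times T\to U\times\CC_w$. The
zeroth direct image of $\mathcal Ox^c$ is a summand of that of the
structure sheaf of a Kummer cover. The latter underlies a mixed Hodge
module \cite{Sa} which is smooth outside
$\Sigma=\bigcup_j\{w=\varphi_j(t)\}$. We may assume that $\Sigma$ is
finite and \'etale over $U$. We may also assume that the
characteristic variety lies in the union of the zero section and the
conormal bundle of $\Sigma$.

Let $\F_\lambda$ denote tensoring with $e^{\lambda w}$ followed by the
zeroth direct image to $U$. This is a fibre of the Fourier transform
in $w$, so it is exact on our modules after shrinking $U$. Hence each
composition factor of $\E_{1/2}$ occurs in $\F_{1/2}(K)$, for some
pure constituent $K$ with strict support.

Tensor the twistor module of $K$ with the rank one harmonic bundle
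with Higgs field $dw/2$, and extend it to $\PP^1\times\PP^1$ by (a).
Over $U\times\CC$ its specialization at parameter $0$ is supported on
the characteristic variety of $K$ translated by $dw/2$. The covectors
in this set with no $dw$-component are the
\[
\tfrac12dw-\tfrac12(dw-d\varphi_j)=\tfrac12d\varphi_j .
\]
Along $U\times\{\infty\}$ the only irregular value is $w/2$. There the
minimal extension is the localization and the vertical Higgs field is
invertible, so there is no contribution to the direct image.

By (b), the direct image to $\PP^1$ commutes with specialization at
$0$ and at $1$. It is therefore generically a wild harmonic bundle
whose Higgs eigenvalues are among the $d\varphi_j/2$, and whose
twistor module gives $\F_{1/2}(K)$ at parameter $1$. By (c), doubling
the exponential factors of $\F_{1/2}(K)$ gives a connection with
spectral forms among the $d\varphi_j$. Doubling is an exact
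equivalence, and by Proposition \ref{STOKES} (i) it sends $\E_{1/2}$
to $\E_1$.
\end{proof}

\subsection{Proof of Theorem \ref{GKZ}}

First let $c$ be rational. Let $L$ be the minimal operator
annihilating the class of the integrand of \eqref{INT} in $\E_1$. It
has order $r\le v$, and its solutions are the integrals \eqref{INT},
which are holomorphic on $U$. The surjection $\CH\to V$ is strictly
compatible with the Stokes filtrations. So by Proposition
\ref{STOKES}, a solution with exponential factor $q$ on a generic ray
is $O(|\tau|^{-P}e^{\Re q})$. We can therefore take $e_p\le P$ and
$\rho_p\le(n+1)vd$, which gives $\kappa\le P$. By Proposition
\ref{SPEC} the spectral forms of $L$ are among the $d\varphi_j$. Both
assertions now follow from Theorems \ref{STURM} and \ref{DISC}.

For real $c$, approximate it by rational points of $k\Delta$. The
rapid decay homology is computed by a finite complex depending
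holomorphically on $c$, and is concentrated in one degree. So each
cycle deforms with $c$, and the integrals converge locally uniformly
in $t$. Fatou's lemma gives the bound for $\Var_I(u)$. The term
$\pi\N(u;I)$ is recovered by translating $I$, as in the proof of
Theorem \ref{STURM}. The bound on discs follows from Hurwitz's
theorem. \qed

\medskip
On the lines studied in \cite{ET} the bound on discs is two-sided.

\begin{corollary}
Assume that $0\in\Int\Delta$ and that $c\in k\Delta$ is rational. Let
$z\in\Omega$ be such that $h_z$ has only Morse critical points, and
let $M$ be the diameter of its set of critical values. For the
functions $u(tz)$ and every disc $D\subset\CC^*$ of radius $\rho$,
\[
\N(\tfrac12D)\le(2nvk)^C(1+\rho M),\qquad
\rho M\le(2nvk)^C(1+\N(D)).
\]
\end{corollary}

\begin{proof}
Here $d=1$ and $\varphi_j=w_jt$, where the $w_j$ are the critical
values of $h_z$. By the expansions in \cite[Section 5]{ET}, every
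$w_jt$ is an exponential factor of $L$ at infinity. By Theorem
\ref{HARM} and Proposition \ref{SPEC}, the set of spectral forms is
therefore $\{w_jdt\}$. Thus $\sigma(D)=\rho M$, and Theorem \ref{DISC}
applies.
\end{proof}

\end{document}
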